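\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}

\def\RR{{\bf R}}
\def\ZZ{{\bf Z}}
\def\bm{{\bf m}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\sC{{\mathscr C}}
\def\sD{{\mathscr D}}
\def\sE{{\mathscr E}}
\def\sV{{\mathscr V}}
\def\B{{\sf B}}
\def\T{{\sf T}}
\def\Or{{\rm O}}
\def\Bord{{\rm Bord}}
\def\Cube{{\rm Cube}}
\def\Cob{{\rm Cob}}
\def\Col{{\rm Col}}
\def\Fact{{\rm Fact}}
\def\Nuc{{\rm Nuc}}
\def\Sec{{\rm Sec}}
\def\Map{{\rm Map}}
\def\Ind{{\rm Ind}}
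\def\glob{{\rm glob}}
\def\FFT{{\sf FFT}}
\def\Cart{{\sf Cart}}
\def\FEmb{{\sf FEmb}}
\def\Fin{{\sf Fin}_*}
\def\Fr{{\sf Fr}}
\def\pt{{\rm pt}}
\def\fd{{\rm fd}}
\def\sh{{\smallint}}
\def\la#1{\langle #1\rangle}

\title{The nuclear cobordism hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the cobordism hypothesis to field theories with infinite-dimensional state spaces and noninvertible time evolution, in every dimension, for arbitrary geometric structures, and for targets without duals.
The main step is to show that geometric bordisms form a Conduch\'e fibration over topological bordisms.
Consequently every geometric field theory is a topological field theory with values in a larger category, whose identity morphisms are time evolutions.
From the topological cobordism hypothesis we deduce that a framed geometric field theory is determined by its values on cubes, up to the choice of completions of its state spaces, and that values on cubes extend to a field theory exactly when they satisfy a higher trace class condition.
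As an application, we show that a field theory is determined by its kinematics and its vacuum.
\end{abstract}

\tableofcontents

\section{Introduction}

The cobordism hypothesis of Baez--Dolan \cite{BD} and Lurie \cite{Lurie} reduces a fully extended topological field theory to one local datum, its value on a point, subject to one finiteness condition, full dualizability.
Grady--Pavlov \cite{GP} extended this statement to bordisms with arbitrary geometric structures.
Their bordism category includes isotopies of cuts, which give it duals and make cylinders invertible.
The theories they classify therefore have dualizable state spaces and invertible time evolution.

A typical Euclidean quantum field theory has neither property.
Its state spaces are infinite-dimensional, and a cylinder of length~$t$ acts by a trace class operator $e^{-tH}$.
One can freely adjoin duals to the target, as proposed in \cite{GP}, but $e^{-tH}$ still has to be inverted, and partition functions become formal traces instead of numbers.
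One can also remove the isotopies.
The bordism category then has no duals, and the geometric cobordism hypothesis fails for it, as explained by Grady--Pavlov \cite{GP2}.
This leaves the question of what the local datum and the finiteness condition should be for such theories.

In this paper we answer that question.
The local datum is the restriction of the theory to cubes.
The finiteness condition, which we call \emph{nuclearity}, says in dimension one that $e^{-tH}$ is of trace class.
Our setting is as follows.
\begin{itemize}
\item The geometric structure $\cS$ is any sheaf on the site $\FEmb_d$ of \cite{GP}.
Examples are Riemannian metrics, conformal structures, and bundles with connection.
We call $\cS$ \emph{framed} if it is equipped with a map to the sheaf of framings.
Examples are immersions into $\RR^d$, translation structures, and the product of any structure with framings.
\item Bordisms are fully extended and come in smooth families.
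They are \emph{thick}, as in the axioms of Segal \cite{Segal} and Kontsevich--Segal \cite{KS}: there are no identity bordisms and no isotopies.
\item The target $\sC$ is any smooth symmetric monoidal $(\infty,d)$-category, globular or $d$-uple.
It is not required to have duals.
\end{itemize}

Denote by $\B$ the topological bordism category, taken with framings in the framed case.
Given $K\to\B$, let $\Bord^\cS_K$ be the category of geometric bordisms whose underlying topological bordism is lifted to~$K$ (Definition~\ref{def.pullback}).
A \emph{strict field theory} is a symmetric monoidal functor $\Bord^\cS_\B\to\sC$.
Our first result turns every such theory into a topological one (see Theorem~\ref{transfer} for a detailed statement).

\begin{theorem}[Transfer theorem]\label{intro.transfer}
Fix $d\ge1$, a geometric structure~$\cS$, and a target~$\sC$.
There is a symmetric monoidal $d$-fold Segal space $\sE=\sE(\cS,\sC)$ over~$\B$ and an equivalence
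$$\Map^\otimes(\Bord^\cS_K,\sC)\simeq\Map^\otimes_{/\B}(K,\sE),$$
natural in the symmetric monoidal $d$-fold Segal space $K$ over~$\B$.
In particular, strict field theories are the same as symmetric monoidal sections of $\sE\to\B$.
\end{theorem}

The geometric bordisms lying over the point $\pt\in\B$ and its identity morphisms are the curvilinear cubes of dimensions $0,\dots,d$.
They form a $d$-uple category $\Cube^\cS$ without identities.
An object of~$\sE$ over~$\pt$ is a \emph{cube functor} $F\colon\Cube^\cS\to\sC$, which is a $d$-dimensional analogue of the semigroup $e^{-tH}$.

\begin{definition}\label{intro.nuclear}
A cube functor is \emph{nuclear} if it is a fully dualizable object of the completion of~$\sE$.
\end{definition}

The identity morphisms of~$\sE$ are the time evolution operators.
A triangle identity in~$\sE$ therefore asks that time evolution factor through a coevaluation and an evaluation.
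It does not ask the same of any identity morphism of~$\sC$.

Cubes cannot determine a strict theory up to isomorphism, even for $d=1$, because a state space has many completions (Remark~\ref{completions}).
To account for this, we allow the values in dimensions less than~$d$ to depend on an auxiliary topological decoration, such as a boundary parametrization.
Thus a \emph{field theory} consists of a Dwyer--Kan equivalence $\B'\to\B$, called a \emph{marking}, and a symmetric monoidal functor $\Bord^\cS_{\B'}\to\sC$.
The moduli space $\FFT(\cS,\sC)$ is the classifying space of the category of such pairs (Definition~\ref{def.fft}).
Partition functions and ind-objects of states are well defined on this moduli space (Proposition~\ref{states}).

\begin{theorem}[Framed nuclear cobordism hypothesis]\label{intro.framed}
Fix $d\ge1$, a framed geometric structure~$\cS$, a target~$\sC$, and a cube functor $F\colon\Cube^\cS\to\sC$.
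The space of extensions of~$F$ to a field theory is contractible if $F$ is nuclear, and is empty otherwise.
\end{theorem}

Without framings, the answer involves an action of $\Or(d)$, as it does in the topological case.

\begin{theorem}[Nuclear cobordism hypothesis]\label{intro.general}
Fix $d\ge1$, a geometric structure~$\cS$, and a target~$\sC$.
The group $\Or(d)$ acts on the space $\Nuc(\cS,\sC)$ of nuclear cube functors (Definition~\ref{def.nuc}), and restriction to cubes yields an equivalence
$$\FFT(\cS,\sC)\simeq\Nuc(\cS,\sC)^{h\Or(d)}.$$
\end{theorem}

We also obtain a classification of strict theories, in which no markings appear.
A \emph{kinematics} is a strict theory defined only on bordisms of dimension less than~$d$ and on cylinders over them.
A \emph{vacuum} assigns a state to each geometric $d$-disk, compatibly with attaching annuli.
See Definition~\ref{def.vacuum} for precise formulations.

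\begin{theorem}\label{intro.vacuum}
Fix $d\ge2$, a geometric structure~$\cS$, a target~$\sC$, and a kinematics~$Z_0$.
If the cube functor of~$Z_0$ is nuclear, the space of strict field theories extending~$Z_0$ is equivalent to the space of nondegenerate vacua for~$Z_0$.
Otherwise it is empty.
\end{theorem}

Theorem~\ref{intro.transfer} is independent of the cobordism hypothesis.
Theorems~\ref{intro.framed}, \ref{intro.general}, and~\ref{intro.vacuum} take the topological cobordism hypothesis as an input, in the form recorded in Theorem~\ref{topological}.
We do not reprove it.
Section~\ref{examples} gives nuclear cube functors with infinite-dimensional state spaces in every dimension.
Verifying nuclearity for an interacting model is an analytic problem, which we do not address.

The proofs rest on the following observations.
\begin{itemize}
\item If a topological bordism is decomposed into two pieces, the ways of cutting a geometric bordism accordingly form a contractible space (Proposition~\ref{cuts}).
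The individual cuts are not isomorphic, but they are connected by cylinders.
\item This requires the absence of identities.
Topologically, an interval of length zero is a composite of two elbows, but it contains no geometric elbows.
\item The geometry is moved from the source to the target.
All Morse theory is then contained in the topological cobordism hypothesis, and the geometric structure never has to be deformed.
This is why rigid structures cause no difficulty.
\end{itemize}

\subsection{Previous work on nontopological field theories}

Field theories with trace class amplitudes were axiomatized by Segal \cite{Segal}.
Germs along hypersurfaces and smooth families come from Stolz--Teichner \cite{ST}.
Kontsevich--Segal \cite{KS} work without identities and discuss the different completions of a state space; the ind-objects in Section~\ref{sec.states} follow their construction.
The relation between thick bordisms and trace class morphisms is due to Stolz--Teichner \cite{Traces}.

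Classification results that allow noninvertible time evolution have been available in low dimensions.
In dimension one the relation to semigroups is classical; see \cite{ST,KS}, and Ludewig--Stoffel \cite{LS} for a general framework with smooth families.
In dimension two, Runkel--Szegedy \cite{RS} and Wedeen \cite{Wedeen} classify nonextended theories that depend only on area, and Sonoda \cite{Sonoda} derived sewing constraints for conformal theories.
We know of no earlier result of this kind for extended theories in arbitrary dimension.

\subsection{Previous work on the cobordism hypothesis and related methods}

Lurie \cite{Lurie} outlined a proof of the topological cobordism hypothesis, Harpaz \cite{Harpaz} treated dimension one, and Grady--Pavlov \cite{GP} give a proof as a special case of their geometric theorem.
The bordism categories of \cite{GP} are developed further in \cite{GP2}, and Kenig--Pavlov \cite{KP} study the resulting moduli spaces.
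We take our notions of geometric structure and cut from \cite{GP}.

We use the theory of Conduch\'e fibrations of $\infty$-categories from Lurie \cite[\S B.3]{HA} and Ayala--Francis \cite{AF}.
The condition in Lemma~\ref{equifibered} is the equifibered condition of Barkan--Steinebrunner \cite{BS}.
Markings are an instance of the anafunctors of Makkai \cite{Makkai}.
The comparison of a topologized space of cuts with a discrete ordered set of cuts is in the tradition of Segal \cite{Foliations} and Galatius--Madsen--Tillmann--Weiss \cite{GMTW}.

\section{Smooth $(\infty,d)$-categories without identities}

In this section we fix conventions and prove three formal lemmas.
All limits, colimits, and fibers are understood in the $\infty$-categorical sense.

\subsection{Smooth $(\infty,d)$-categories}\label{sec.conventions}

A \emph{sheaf} without further qualification is a sheaf of spaces on the site $\Cart$ of cartesian spaces.
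We identify a space with its constant sheaf.
We use two standard facts, for which see Schreiber \cite{Schreiber}.
First, the stalks at $0\in\RR^n$, $n\ge0$, preserve colimits and finite limits and jointly detect equivalences.
Second, the inclusion of constant sheaves has a left adjoint~$\sh$, the \emph{shape}, which preserves finite products and inverts smooth homotopy equivalences.
By naturality, the map from a stalk of~$Y$ to $\sh Y$ factors through the restriction to $Y(\RR^0)$.

A \emph{$d$-uple Segal object} is a $d$-fold simplicial object that satisfies the Segal condition in every direction.
Omitting all degeneracy maps gives the notion of a \emph{$d$-uple semi-Segal object}.
A \emph{$d$-fold Segal space} is a $d$-uple Segal space that is globular: if $m_i=0$, its value on $\bm=(m_1,\dots,m_d)$ is independent of $m_{i+1},\dots,m_d$.
Completeness is assumed only when stated.
A \emph{symmetric monoidal} object is a functor $Y$ on the category $\Fin$ of pointed finite sets such that the Segal maps $Y\la\ell\to Y\la1^\ell$ are equivalences.
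We write $\Map^\otimes$ for spaces of natural transformations of functors on~$\Fin$.
When a map or fiber product involves an object without degeneracies, we forget the degeneracies of the other objects.

\begin{definition}
A \emph{target} is a symmetric monoidal $d$-uple Segal object $\sC$ in sheaves that is complete in every direction.
\end{definition}

These are the fibrant objects of the multiple model structure of \cite[\S2.1]{GP}, so they include the globular smooth symmetric monoidal $(\infty,d)$-categories.
Nonglobular targets, such as the double category of lax squares in a 2-category, allow noninvertible values on the side faces of a bordism.
A category $\sC_0$ without smooth structure gives the target $U\mapsto\prod_{u\in U}\sC_0$.
Maps from a sheaf $Y$ to this target are maps $Y(\RR^0)\to\sC_0$, so theories with no smoothness requirement are included.

\subsection{Completion and markings}

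The inclusion of $d$-fold Segal spaces into $d$-uple Segal spaces has a right adjoint, which we denote by $\glob$ (Haugseng \cite[\S4]{Spans}).
The inclusion of complete $d$-fold Segal spaces into $d$-fold Segal spaces has a left adjoint $Y\mapsto\widehat Y$, which preserves finite products.
Both adjunctions therefore pass to symmetric monoidal objects.
A map is inverted by completion if and only if it is a \emph{Dwyer--Kan equivalence}, meaning that it is essentially surjective and induces Dwyer--Kan equivalences on hom objects.
The map $Y\to\widehat Y$ is surjective on path components of objects and induces the completion map on every hom object.
See Lurie \cite[\S1.2]{Goodwillie} and Haugseng \cite{Spans} for these facts.
We write $\widehat Y^\times$ for the space of objects of~$\widehat Y$.

\begin{lemma}\label{marking}
Let $q\colon E\to B$ be a map of symmetric monoidal $d$-fold Segal spaces, and let $\Sec(\widehat q)$ be the space of symmetric monoidal sections of $\widehat E\to\widehat B$.
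Let $\cM$ be the $\infty$-category of symmetric monoidal maps $B'\to E$ for which $B'\to B$ is a Dwyer--Kan equivalence.
\begin{enumerate}
\item Completion induces an equivalence $|\cM|\simeq\Sec(\widehat q)$.
\item Given an object $e$ of~$E$, let $\cM_e$ be the $\infty$-category of objects of~$\cM$ equipped with a lift of~$e$ to~$B'$.
Then $|\cM_e|$ is the fiber over~$e$ of the evaluation map
$\Sec(\widehat q)\to\widehat E^\times\times_{\widehat B^\times}\{q(e)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define \emph{surjective equivalences} of $d$-fold Segal spaces by induction.
For $d=0$ they are the equivalences.
For $d>0$ they are the maps that are surjective on path components of objects and induce surjective equivalences on hom objects.
They are Dwyer--Kan equivalences, they are stable under base change, and they include $E\to\widehat E$.

Completion, as a functor from symmetric monoidal objects over~$E$ to complete symmetric monoidal objects over~$\widehat E$, has the right adjoint $A\mapsto E\times_{\widehat E}A$.
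The projection $E\times_{\widehat E}A\to A$ is a surjective equivalence, so the counit is invertible.
Hence the adjunction restricts to one between $\cM$ and the $\infty$-category of those $A\to\widehat E$ for which $A\to\widehat B$ is an equivalence.
The latter is the $\infty$-groupoid $\Sec(\widehat q)$.
Adjoint functors induce equivalences of classifying spaces, which proves the first claim.
The same adjunction for pointed objects identifies $|\cM_e|$ with the space of pointed sections of $(\widehat E,e)\to(\widehat B,q(e))$, which is the stated fiber.
\end{proof}

\subsection{Conduch\'e maps}

Let $Y$ be a semi-Segal space, $A$ a Segal space, and $p\colon Y\to A$ a semisimplicial map.
For a simplicial space $K$ over~$A$, set $Y_K=Y\times_AK$.
Degenerate simplices of~$K$ contribute to this fiber product.
For example, the edges of $Y_{\Delta^0}$ are all the edges of~$Y$ that lie over one identity morphism.

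\begin{definition}
Fix $y\in Y_1$, $\tau\in A_2$, and a path from $p(y)$ to the long edge $d_1\tau$.
For $k\ge0$, let $\Fact(y,\tau)_k$ be the fiber of
$$Y_{k+2}\to Y_1\times_{A_1}A_{k+2}$$
over $(y,s_1^k\tau)$, where the maps to $Y_1$ and~$A_1$ take the long edge.
The inner face maps make $\Fact(y,\tau)$ a semisimplicial space.
We call $p$ a \emph{Conduch\'e map} if $|\Fact(y,\tau)|$ is contractible for all such data.
\end{definition}

Conduch\'e maps are stable under base change along maps of Segal spaces, since base change does not alter the spaces $\Fact(y,\tau)$.

\begin{lemma}\label{conduche}
Let $Y$ be a sheaf of semi-Segal spaces, $A$ a Segal space, and $Y\to A$ a map that is a Conduch\'e map on every stalk.
Fix $\Delta^n\to A$ and $0<j<n$, and set $\Lambda=\Delta^{\{0,\dots,j\}}\cup\Delta^{\{j,\dots,n\}}$.
For every sheaf $C$ of complete Segal spaces, the restriction map
$\Map(Y_{\Delta^n},C)\to\Map(Y_\Lambda,C)$
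is an equivalence.
\end{lemma}

\begin{proof}
Let $Z\mapsto Z^+$ be left adjoint to forgetting degeneracies, so that $Z^+_n=\coprod_{[n]\twoheadrightarrow[k]}Z_k$ and $|Z^+|\simeq|Z|$.
We must show that $Y_\Lambda^+\to Y_{\Delta^n}^+$ is inverted by the localization to sheaves of complete Segal spaces.
The Segal and completeness conditions involve only finite limits, so both the stalk functors and their right adjoints preserve local objects.
Hence the localization commutes with stalks, as does $(-)^+$.
We may therefore assume that $Y$ is a semi-Segal space.

On semi-Segal spaces, $(-)^+$ adjoins identities and produces Segal spaces.
These are complete, because no composite involving an old edge is a new identity.
Thus $Y_{\Delta^n}^+\to[n]$ is a functor of $\infty$-categories.
Take $a<b<c$ in~$[n]$ and a morphism $y$ over $a<c$.
The $\infty$-category of factorizations of~$y$ through the fiber over~$b$ has nerve $\Fact(y,\tau)^+$, where $\tau$ is the image of the simplex $abc$.
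It is therefore weakly contractible.
By the Conduch\'e criterion (Ayala--Francis \cite[\S1.2]{AF}, Lurie \cite[\S B.3]{HA}), base change along a functor to~$[n]$ with this property preserves colimits of $\infty$-categories.
Applying this to the pushout $\{0,\dots,j\}\sqcup_{\{j\}}\{j,\dots,n\}=[n]$ proves the claim.
\end{proof}

The next lemma lets us replace degenerate simplices by cylinders.

\begin{lemma}\label{units}
Let $\cF$ be a Segal space and let $I$ be the terminal semisimplicial space.
A map $I\to\cF$ that sends the vertex to~$\tau$ and the edge to an invertible morphism is homotopic to the map given by the iterated degeneracies of~$\tau$.
\end{lemma}

\begin{proof}
Both maps factor through the subobject $\cF'\subset\cF$ of chains of invertible morphisms.
This is a groupoid object, hence the \v Cech nerve of $\cF_0\to|\cF'|$.
A map from $I$ to this \v Cech nerve is a map $|I|\to|\cF'|$ together with a lift of the vertex to~$\cF_0$.
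Since $|I|$ is contractible, evaluation at the vertex is an equivalence $\Map(I,\cF')\simeq\cF_0$.
\end{proof}

\section{The smooth $(\infty,d)$-category of thick bordisms}

In this section we define geometric bordisms, obtain topological bordisms as their shape, and define field theories.

\subsection{Thick bordisms}

The objects of the site $\FEmb_d$ are submersions $M\to U$ with $d$-dimensional fibers and $U\in\Cart$.
Its morphisms are fiberwise open embeddings, and its covers are open covers of total spaces.
A \emph{geometric structure} is a sheaf of spaces on $\FEmb_d$.
We write $*$ for the terminal structure and $\Fr$ for the sheaf of trivializations of the vertical tangent bundle.

A \emph{cut} $C$ of $M\to U$ is a partition $M=C_<\sqcup C_=\sqcup C_>$ by the sign of some smooth function that has $0$ as a fiberwise regular value.
We write $C<C'$ if $C_\le\subset C'_<$.
This relation is transitive.

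\begin{definition}
Fix $\bm=(m_1,\dots,m_d)$.
A \emph{thick $\bm$-cell} over~$U$ is an object $M\to U$ of $\FEmb_d$ together with cuts $C^i_0<\dots<C^i_{m_i}$ for each direction $1\le i\le d$, subject to two conditions.
\begin{enumerate}
\item Any collection of cuts from distinct directions is fiberwise transverse.
\item The \emph{core} $\bigcap_i\bigl((C^i_0)_\ge\cap(C^i_{m_i})_\le\bigr)$ is proper over~$U$.
\end{enumerate}
An isomorphism of cells is a germ along the cores of a diffeomorphism over~$U$ that preserves all cuts.
An \emph{$\cS$-structure} on a cell is a point in the colimit of $\cS(M'\to U)$ over open neighborhoods $M'$ of the core.
Let $\Bord^\cS_\bm$ be the sheaf associated to the presheaf of $\infty$-groupoids of thick $\bm$-cells with $\cS$-structure.
Deleting cuts defines face maps, and disjoint union defines a symmetric monoidal structure.
We abbreviate $\Bord^*$ as~$G$.
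\end{definition}

The object $\Bord^\cS$ is a $d$-uple semi-Segal object.
Indeed, on stalks a cell is a germ along the compact core of the central fiber, and an inner cut writes this core as a union of two compact sets.
Germs of manifolds with cuts glue along such unions, and so do germs of sections of a sheaf (Lurie \cite[\S7.3.4]{HTT}).

\begin{lemma}\label{shape}
Every family in $G_\bm$ is locally isomorphic to a constant family.
Consequently $\sh$ preserves all fiber products over~$G_\bm$.
\end{lemma}

\begin{proof}
Cuts in the same direction are disjoint and cuts in distinct directions are transverse.
Hence near each point of~$M$ there are coordinates over~$U$ in which all cuts through that point are coordinate hyperplanes.
By a partition of unity, the coordinate vector fields of~$U$ lift to vector fields tangent to all cuts.
Since the core is proper over~$U$, their flows trivialize a neighborhood of the core locally on~$U$.

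It follows that $G_\bm$ is a coproduct of deloopings ${\bf B}H$, where $H$ is the sheaf of automorphisms of a cell over~$\RR^0$.
If $Y_1,Y_2\to{\bf B}H$ have fibers $F_1,F_2$, then $Y_1$, $Y_2$, and $Y_1\times_{{\bf B}H}Y_2$ are the homotopy quotients of $F_1$, $F_2$, and $F_1\times F_2$ by~$H$.
The shape preserves colimits and finite products.
It therefore takes these to the homotopy quotients of $\sh F_1$, $\sh F_2$, and $\sh F_1\times\sh F_2$ by $\sh H$, which form a pullback square over ${\rm B}\sh H$.
\end{proof}

\subsection{Topological bordisms}

From now on, $\theta$ denotes either $*$ or~$\Fr$, and $\cS$ is equipped with a map to~$\theta$.
We refer to these as the unframed and the framed case.
Set
$$\T=\sh\Bord^\theta,\qquad p\colon\Bord^\cS\to\Bord^\theta\to\T.$$
By Lemma~\ref{shape}, in the unframed case $\T_\bm$ is the disjoint union of the classifying spaces of the diffeomorphism groups of $\bm$-cells, and $\T$ is a $d$-uple semi-Segal space.
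In the framed case, the fiber of $\T\to\sh G$ over a cell is its space of framings.
Spaces of framings take gluings to fiber products, so $\T$ is again semi-Segal.

A \emph{cylinder in direction~$i$} is a cell of the form $Y\times[0,1]\subset Y\times\RR$, where the cuts in direction~$i$ are $Y\times\{0\}$ and $Y\times\{1\}$ and the other cuts are pulled back from~$Y$.
It may carry any structure.

\begin{lemma}\label{degeneracies}
The object $\T$ extends uniquely to a symmetric monoidal $d$-uple Segal space.
Every cylinder lies in the path component of a degenerate edge.
\end{lemma}

\begin{proof}
Fix a direction~$i$ and consider cells with $m_i=0$.
Germs of vector fields that are positively transverse to the cut in direction~$i$ and tangent to the other cuts form a nonempty convex set.
By Lemma~\ref{shape}, adding such a vector field to the data does not change the shape.
Its flow identifies the cell with the germ of $Y\times\RR$ at $Y\times\{0\}$ and so produces a cylinder $Y\times[0,1]$.
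This construction commutes with disjoint unions and with faces in the other directions, and it preserves cylinders in the other directions.
Attaching $Y\times[-s,0]$ for $0\le s\le1$ to a cell with source~$Y$ gives a homotopy from the identity map to composition with the cylinder.
The same holds at the target.
Framings extend over cylinders uniquely up to contractible choice.

Thus cylinders are \emph{quasi-units}, that is, units up to homotopy.
Haugseng \cite{Units} proves that a semi-Segal object in an $\infty$-category with finite limits that admits a quasi-unit extends uniquely to a Segal object, and likewise for maps that preserve quasi-units.
We apply this in one direction at a time.
The last claim holds because any two quasi-units are homotopic.
\end{proof}

\begin{definition}
The \emph{topological bordism category} is $\B=\glob(\T)$.
We write $\pt$ for the object given by the origin of~$\RR^d$, with the coordinate cuts and the standard $\theta$-structure.
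\end{definition}

This is the usual presentation of the unoriented or framed bordism category before completion: its cells are compact manifolds with corners whose side faces are trivialized as cylinders.
See Remark~\ref{models} for other models.

\begin{lemma}\label{equifibered}
For every $\ell\ge0$, disjoint union induces an equivalence $(\Bord^\cS)^\ell\simeq\Bord^\cS\times_\T\T^\ell$.
\end{lemma}

\begin{proof}
Fix a multidegree.
The fiber of $G^\ell\to G$ over a cell is the finite set of labelings of the components of its core by $1,\dots,\ell$.
By Lemma~\ref{shape}, the map $\sh G^\ell\to\sh G$ has the same fibers, and $G^\ell\simeq G\times_{\sh G}\sh G^\ell$.
A structure on a disjoint union is a structure on each summand, so $(\Bord^\cS)^\ell\simeq\Bord^\cS\times_GG^\ell$.
The same formula for~$\theta$, together with Lemma~\ref{shape}, gives $\T^\ell\simeq\T\times_{\sh G}\sh G^\ell$.
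Combining the three equivalences proves the claim.
\end{proof}

\subsection{Field theories}

\begin{definition}\label{def.pullback}
For a $d$-fold simplicial space $K$ over~$\T$, or a functor from $\Fin$ to such spaces, set
$$\Bord^\cS_K=\Bord^\cS\times_\T K,\qquad\Cube^\cS=\Bord^\cS_{\{\pt\}}.$$
A \emph{cube functor} is a map $\Cube^\cS\to\sC$.
A \emph{strict field theory} is a symmetric monoidal map $\Bord^\cS_\B\to\sC$.
\end{definition}

Thus a cell of $\Cube^\cS$ is a subdivided cube with a germ of an $\cS$-structure, identified up to isotopy with a standard cube.
In the framed case this identification includes a homotopy of the induced framing to the standard one.
The side faces of a cell of $\Bord^\cS_\B$ are cylinders topologically, but their geometry is arbitrary.

\begin{definition}\label{def.fft}
A \emph{marking} is a Dwyer--Kan equivalence $\B'\to\B$ of symmetric monoidal $d$-fold Segal spaces.
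A \emph{field theory} is a marking together with a symmetric monoidal map $Z\colon\Bord^\cS_{\B'}\to\sC$.
A morphism $(\B'',Z')\to(\B',Z)$ is a map of markings $\B''\to\B'$ together with an equivalence between $Z'$ and the pullback of~$Z$.
We denote the classifying space of this $\infty$-category by $\FFT(\cS,\sC)$.

An \emph{extension} of a cube functor~$F$ is a field theory $(\B',Z)$, a lift of $\pt$ to~$\B'$, and an equivalence between $F$ and the resulting restriction of~$Z$ to $\Cube^\cS$.
The \emph{space of extensions} is the classifying space of the $\infty$-category of these data.
\end{definition}

A marking induces equivalences on spaces of $d$-morphisms with fixed boundary.
So it decorates only bordisms of dimension less than~$d$.

\section{The nuclear cobordism hypothesis}

The proof has three steps.
\begin{itemize}
\item In Proposition~\ref{cuts}, we show that $p\colon\Bord^\cS\to\T$ is a Conduch\'e map in every direction.
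\item In Section~\ref{sec.transfer}, we deduce that the pushforward of~$\sC$ along~$p$ satisfies the Segal conditions. This proves the transfer theorem.
\item We apply the topological cobordism hypothesis to the completion of this pushforward, and use Lemma~\ref{marking} to return to field theories.
\end{itemize}
We begin with the last step and prove the supporting statements afterward.

\subsection{Proof of the nuclear cobordism hypothesis}

Consider functors $K$ from $\Fin$ to $d$-fold simplicial spaces, equipped with a map to~$\T$.
The assignment $K\mapsto\Bord^\cS_K$ preserves colimits, because colimits of sheaves are stable under base change.
Hence there is an object $\sD$ over~$\T$ and a natural equivalence
\begin{equation}\label{represent}
\Map^\otimes_{/\T}(K,\sD)\simeq\Map^\otimes(\Bord^\cS_K,\sC).
\end{equation}

\begin{theorem}[Transfer theorem]\label{transfer}
Fix $d\ge1$, a geometric structure $\cS\to\theta$, and a target~$\sC$.
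Then $\sD$ is a symmetric monoidal $d$-uple Segal space.
Set $\sE=\glob(\sD)$, with its projection $q\colon\sE\to\B$.
For every $d$-fold Segal space $K$ over~$\B$ there is a natural equivalence
$$\Map_{/\B}(K,\sE)\simeq\Map(\Bord^\cS_K,\sC).$$
If $K\to\B$ is symmetric monoidal, there is a compatible natural equivalence
$$\Map^\otimes_{/\B}(K,\sE)\simeq\Map^\otimes(\Bord^\cS_K,\sC).$$
\end{theorem}

\begin{remark}\label{unwind}
Taking $K$ to be the free $k$-morphism describes the cells of~$\sE$.
A $k$-morphism over a topological bordism~$W$ assigns values in~$\sC$ to all geometric cells whose topological type is $W$, an iterated source or target of~$W$, or an iterated cylinder over one of these.
The values must be compatible with attaching cylinders.
The value of a composite is computed by cutting a geometric cell along any cut of the prescribed topological type.
An identity morphism is given by the values on cylinders.

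In particular, a unit and a counit in~$\sE$ over a pair of cancelling handles assign values to all geometric handles of these two types.
The triangle identity says that whenever two such handles glue to a cylinder, their values compose to the value already assigned to that cylinder.
\end{remark}

For a complete symmetric monoidal $d$-fold Segal space~$A$, let $A^\fd\subset A$ be the maximal subcategory with duals.
Its objects are the \emph{fully dualizable} objects, and $(A^\fd)^\times$ is a union of path components of~$A^\times$ (Lurie \cite[\S2.3]{Lurie}).

\begin{definition}\label{def.nuc}
By Theorem~\ref{transfer}, a cube functor is an object of~$\sE$ over~$\pt$.
It is \emph{nuclear} if its image in~$\widehat\sE$ is fully dualizable.
The \emph{space of nuclear cube functors} is
$$\Nuc(\cS,\sC)=(\widehat\sE^\fd)^\times\times_{\widehat\B^\times}\{\pt\}.$$
\end{definition}

Every point of this space is represented by a cube functor, since $\sE\to\widehat\sE$ is surjective on objects and an invertible 1-bordism with target $\pt$ is an interval.

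We now state the topological input.
See Lurie \cite[Theorems 2.4.6, 2.4.26, and 3.1.8]{Lurie} and, for the first two parts, Grady--Pavlov \cite[\S4.1]{GP}.
The third part is used only for Theorem~\ref{intro.vacuum}.

\begin{theorem}[The topological cobordism hypothesis]\label{topological}
The category $\widehat\B$ has duals.
The following hold naturally in a complete symmetric monoidal $d$-fold Segal space~$A$.
\begin{enumerate}
\item In the framed case, evaluation at $\pt$ is an equivalence $\Map^\otimes(\widehat\B,A)\simeq(A^\fd)^\times$.
\item In the unframed case, $\Map^\otimes(\widehat\B,A)\simeq((A^\fd)^\times)^{h\Or(d)}$, where $\Or(d)$ acts through the first part by rotating framings.
\item In the unframed case, suppose that $d\ge2$ and $A$ has duals.
Let $Z_0$ be a symmetric monoidal functor from the $(d-1)$-dimensional unoriented bordism category to~$A$.
Evaluation on the disk identifies the space of extensions of~$Z_0$ to~$\widehat\B$ with the space of $\Or(d)$-equivariant $d$-morphisms $1\to Z_0(S^{d-1})$ that are \emph{nondegenerate}, that is, units of an adjunction between the values of~$Z_0$ on the two hemispheres.
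\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{intro.framed} and \ref{intro.general}]
By Theorem~\ref{transfer}, a field theory is a symmetric monoidal map $\B'\to\sE$ such that $\B'\to\B$ is a Dwyer--Kan equivalence.
By naturality, the $\infty$-category of field theories is the category $\cM$ of Lemma~\ref{marking}, and the $\infty$-category of extensions of~$F$ is~$\cM_F$.
Thus $\FFT(\cS,\sC)\simeq\Sec(\widehat q)$, which is the fiber of
$$\Map^\otimes(\widehat\B,\widehat\sE)\to\Map^\otimes(\widehat\B,\widehat\B)$$
over the identity.

In the framed case, Theorem~\ref{topological}(1) identifies this fiber with $\Nuc(\cS,\sC)$.
By Lemma~\ref{marking}(2), the space of extensions of~$F$ is the fiber over~$F$ of
$$\Nuc(\cS,\sC)\to\widehat\sE^\times\times_{\widehat\B^\times}\{\pt\}.$$
This map is the inclusion of the path components of fully dualizable objects.
Its fiber is therefore contractible if $F$ is nuclear and empty otherwise.

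In the unframed case, Theorem~\ref{topological}(2) shows that $(\widehat\sE^\fd)^\times\to\widehat\B^\times$ is $\Or(d)$-equivariant, and that the identity functor of~$\widehat\B$ makes $\pt$ a homotopy fixed point.
Hence $\Or(d)$ acts on the fiber $\Nuc(\cS,\sC)$.
Homotopy fixed points commute with fibers, so $\Sec(\widehat q)\simeq\Nuc(\cS,\sC)^{h\Or(d)}$.
\end{proof}

\begin{remark}\label{models}
These proofs use only the map $\B\to\T$ and Theorem~\ref{topological}.
One may replace $\B$ by any model of the topological bordism category that maps to~$\T$, and $\sE$ by its pullback to that model.
For the model of Lurie \cite{Lurie} and Calaque--Scheimbauer \cite{CS}, such a map is obtained by choosing strictly increasing regular values and taking the cuts they define.
\end{remark}

\subsection{The space of cuts}

This section contains the geometric part of the argument.

\begin{proposition}\label{cuts}
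Fix a direction~$i$, degrees $m_j$ for all $j\ne i$, and $\ell\ge0$.
The resulting map $(\Bord^\cS)^\ell\to\T^\ell$, from a sheaf of semi-Segal spaces to a Segal space, is a Conduch\'e map on every stalk.
\end{proposition}

\begin{proof}
By Lemma~\ref{equifibered} and base change, we may assume $\ell=1$.
Subscripts denote the degree in direction~$i$.
Let $X$ be a stalk of $\Bord^\cS$, and fix $x\in X_1$ and a factorization $\tau$ of~$p(x)$.
Thus $x$ is a germ at $0\in\RR^n$ of a family of cells with $\cS$-structure.
Let $W\in G_1(\RR^0)$ be its central fiber, with the structure forgotten.
An \emph{inner cut} of a cell is a germ along the core of a cut~$c$ with $C^i_0<c<C^i_1$ that satisfies the transversality condition with the cuts in the other directions.

\paragraph{Step 1 (geometric and topological cuts):}
Let $P_k$ be the fiber of $G_{k+2}\to G_1$ over~$W$.
It is the sheaf of smooth families of chains $c_0<\dots<c_k$ of inner cuts of~$W$.
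Let $\cF_k$ be the fiber of $\T_{k+2}\to\T_1$ over $p(x)$.
Then $\cF$ is the Segal space of factorizations of~$p(x)$, and $\tau\in\cF_0$.
Inner cuts do not change the core, so
\begin{equation}\label{innercuts}
\Bord^\cS_{k+2}\simeq\Bord^\cS_1\times_{G_1}G_{k+2},
\end{equation}
and similarly for~$\theta$.
By Lemma~\ref{shape}, we obtain an equivalence of semisimplicial spaces $\cF\simeq\sh P$.

By \eqref{innercuts}, the fiber of $X_{k+2}\to X_1$ over~$x$ is the set $A_k$ of chains $c_0<\dots<c_k$ of inner cuts of the germ of a family~$x$.
Write $c\mapsto c(0)$ for restriction to~$W$.
Every inner cut of~$W$ is such a restriction, by local triviality.
By properness of the core, $c<c'$ holds if and only if $c(0)<c'(0)$.
The map $A_k\to\cF_k$ is the composite $A_k\to P_k(\RR^0)\to\sh P_k$, and by definition
$$\Fact(x,\tau)_k=A_k\times_{\cF_k}\{s_0^k\tau\}.$$

\paragraph{Step 2 (collars and graphs):}
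A \emph{collar} in~$W$ is an inner cut~$Y$ together with a germ along the core of a vector field~$\xi$ that is positively transverse to~$Y$, is tangent to all cuts in directions $j\ne i$, and vanishes near $C^i_0$ and~$C^i_1$.
Every inner cut admits such a vector field, by a partition of unity.
Let $\Col$ be the sheaf of smooth families of collars in~$W$.

The flow $\varphi_t$ of~$\xi$ preserves the core.
Hence it exists on the core for all time, and on some neighborhood of the core for any bounded time.
An orbit crosses $Y_=$ at most once, since it can cross only from $Y_<$ to~$Y_>$.
So $(y,t)\mapsto\varphi_t(y)$ is an open embedding of a neighborhood of $(Y_=\cap{\rm core})\times\RR$ in $Y_=\times\RR$, and in these coordinates the cuts in the other directions are independent of~$t$.
Let $f$ be a germ along $Y_=\cap{\rm core}$ of a smooth function on~$Y_=$.
Its \emph{graph} $Y_f$ is the inner cut that is given by the sign of $t-f(y)$ in these coordinates and agrees with~$Y$ elsewhere.
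The cut $Y_f$ determines~$f$, and $Y_f<Y_g$ if and only if $f<g$ on $Y_=\cap{\rm core}$.

Being a graph is an open condition on the collar.
Precisely, suppose that a fixed inner cut~$c$ of~$W$ is a graph for one member of a smooth family of collars.
Then $c$ is transverse to the vector field of that member.
By the implicit function theorem and compactness of the core, $c$ is the graph of a smooth family of functions for all nearby members.

Let $Q_k$ be the sheaf of collars together with functions $f_0<\dots<f_k$.
These sheaves form a semisimplicial object augmented over $\Col$, and taking graphs defines a map $Q\to P$.
Each map $Q_k\to\Col$ has the section $f_r=r$, and linear interpolation is a smooth deformation retraction onto this section.
Hence $\sh Q_k\simeq\sh\Col$ for every~$k$.

\paragraph{Step 3 (replacing degeneracies by a collar):}
Choose an inner cut $Y$ in the path component of $\tau\in\sh P_0$, and a collar $\varepsilon=(Y,\xi)$.
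Let $I_k$ be the fiber of $\sh Q_k\to\sh\Col$ over~$\varepsilon$.
By Step~2, $I$ is the terminal semisimplicial space.
The composite $I\to\sh Q\to\sh P\simeq\cF$ sends the vertex to~$Y$ and the edge to the pair of graphs of the constants $0$ and~$1$.
The region between these graphs is a cylinder, so it is invertible in~$\T$ by Lemma~\ref{degeneracies}.
The forgetful functor from a category of factorizations reflects invertibility, so the edge is invertible in~$\cF$.
Lemma~\ref{units} now gives an equivalence of semisimplicial spaces
\begin{equation}\label{factI}
\Fact(x,\tau)\simeq A\times_\cF I.
\end{equation}

\paragraph{Step 4 (the cuts inside a collar):}
Regard $A_k$ as a constant sheaf, mapping to~$P_k$ by $c\mapsto c(0)$, and set $R_k=A_k\times_{P_k}Q_k$.
We claim that $|R|\to\Col$ is an equivalence of sheaves.
Pass to a stalk and take the fiber over a germ $e$ of a family of collars.
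By the openness established in Step~2, the fiber of~$R$ is the semisimplicial set of chains $c_0<\dots<c_k$ in
$$\{c\in A_0\mid c(0)\text{ is a graph for the collar }e(0)\}.$$
Every finite subset of this set has a strict upper bound: take the graph of a large constant and extend it to an inner cut of~$x$.
Thus the semisimplicial set is nonempty, and the inclusion of any finite subcomplex extends over a cone.
Its realization is therefore contractible, which proves the claim.

\paragraph{Step 5 (passing to shapes):}
Next we show that the natural map $\sh R_k\to A_k\times_{\cF_k}\sh Q_k$ is an equivalence.
Let $\widetilde Q_k\to G_{k+2}$ be the sheaf of cells equipped with a collar for which the $k+1$ inner cuts in direction~$i$ are graphs.
Then $Q_k\to P_k$ is obtained from this map by taking fibers over $W\in G_1$.
By Lemma~\ref{shape} for~$G_1$, the map $\sh Q_k\to\sh P_k$ is a base change of $\sh\widetilde Q_k\to\sh G_{k+2}$.
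By Lemma~\ref{shape} for $G_{k+2}$, its fiber over $c\in P_k(\RR^0)$ is therefore $\sh(\{c\}\times_{P_k}Q_k)$.
Taking the coproduct over $A_k$ proves the assertion.

Since $\sh$ preserves colimits, Step~4 now shows that $|A\times_\cF\sh Q|\to\sh\Col$ is an equivalence.
Realization commutes with taking the fiber over $\varepsilon\in\sh\Col$, so $|A\times_\cF I|$ is contractible.
By \eqref{factI}, so is $|\Fact(x,\tau)|$.
\end{proof}

\subsection{Proof of the transfer theorem}\label{sec.transfer}

\begin{proof}[Proof of Theorem \ref{transfer}]
Write $\Gamma^\ell=\Fin(\la\ell,-)$.
A point $\sigma=(\sigma_1,\dots,\sigma_\ell)$ of $\T\la\ell_\bm$ is a map $K=\Gamma^\ell\times\Delta^\bm\to\T$.
By \eqref{represent}, the fiber of $\sD\la\ell_\bm\to\T\la\ell_\bm$ over~$\sigma$ is $\Map^\otimes(\Bord^\cS_K,\sC)$.

\paragraph{The Segal condition in direction $i$:}
Fix $0<j<m_i$.
Let $K'\subset K$ be obtained by replacing the factor $\Delta^{m_i}$ with $\Delta^{\{0,\dots,j\}}\cup\Delta^{\{j,\dots,m_i\}}$.
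Since $\T$ satisfies the Segal condition, it suffices to show that $\Map^\otimes(-,\sC)$ inverts $\Bord^\cS_{K'}\to\Bord^\cS_K$.
Evaluate this map on an object $\la r$ of $\Fin$ and on fixed degrees $n_h$ in the directions $h\ne i$.
The result is a coproduct, indexed by the maps $\la\ell\to\la r$ and $[n_h]\to[m_h]$, of maps of the kind considered in Lemma~\ref{conduche}.
That lemma applies by Proposition~\ref{cuts}.
So the evaluated map is inverted by mapping into any sheaf of complete Segal spaces, in particular into any such evaluation of~$\sC$.
A space of natural transformations is a limit of mapping spaces between evaluations, which proves the claim.

\paragraph{The symmetric monoidal structure:}
Let $\mathcal I$ be the category of maps $f\colon\la\ell\to\la r$ in~$\Fin$.
Let $y(f)$ be the pullback of $(\Bord^\cS)^r\to\T^r$ along $f_*\sigma\colon\Delta^\bm\to\T^r$.
Then $\Bord^\cS_K\la r=\coprod_fy(f)$, so $\Bord^\cS_K$ is the left Kan extension of~$y$ along $\mathcal I\to\Fin$.
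Hence $\Map^\otimes(\Bord^\cS_K,\sC)$ is the space of natural transformations $y\to\sC|_{\mathcal I}$.

Let $\mathcal P$ be the poset of subsets $J\subset\{1,\dots,\ell\}$, ordered by reverse inclusion.
The support functor $s\colon\mathcal I\to\mathcal P$, given by $s(f)=\{j\mid f(j)\ne*\}$, has a left adjoint~$\iota$, which sends $J$ to the projection $\la\ell\to J\sqcup\{*\}$.
The counit $\iota s(f)\to f$ sends no element of $s(f)$ to the basepoint, so it acts by taking disjoint unions.
By Lemma~\ref{equifibered}, the functor $y$ inverts it.
Thus $y\simeq y\iota s$.
Since $s^*$ is left adjoint to~$\iota^*$, natural transformations $y\to\sC|_{\mathcal I}$ are the same as natural transformations from $y\iota$ to the functor $J\mapsto\sC^J$ on~$\mathcal P$.
The latter functor is right Kan extended from the singletons.
We conclude that
\begin{equation}\label{productformula}
\Map^\otimes(\Bord^\cS_K,\sC)\simeq\prod_{j=1}^\ell\Map(\Bord^\cS\times_{\T,\sigma_j}\Delta^\bm,\sC).
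\end{equation}
Together with $\T\la\ell\simeq\T^\ell$, this is the Segal condition $\sD\la\ell\simeq\sD\la1^\ell$.

\paragraph{The universal property:}
For $\ell=1$, formula \eqref{productformula} says that $\Map_{/\T}(K,\sD)\simeq\Map(\Bord^\cS_K,\sC)$ for $K=\Delta^\bm$, where monoidal structures are now forgotten.
Both sides take colimits in~$K$ to limits, so this holds for all $d$-fold simplicial spaces over~$\T$.
If $K$ is a $d$-fold Segal space, then maps $K\to\sD$ over~$\T$ are the same as maps $K\to\glob(\sD)$ over $\glob(\T)$.
This gives the first equivalence.
The same adjunction applied to \eqref{represent} gives the second.
\end{proof}

\section{Vacua and state spaces}

In this section we draw two consequences whose statements involve no markings.

\subsection{Reconstruction from the vacuum}

We work in the unframed case, with $d\ge2$.
For a $d$-fold Segal space~$Y$, let $Y^{<d}\to Y$ be obtained by evaluating on $[0]$ in direction~$d$ and extending constantly.
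The completion of $\B^{<d}$ is the $(d-1)$-dimensional unoriented bordism category, since a germ of a bicollar is a contractible choice.

\begin{definition}\label{def.vacuum}
A \emph{kinematics} is a symmetric monoidal map $Z_0\colon\Bord^\cS_{\B^{<d}}\to\sC$.
By Theorem~\ref{transfer}, we may regard it as a map $\B^{<d}\to\sE$ over~$\B$.
A \emph{vacuum} for~$Z_0$ is an $\Or(d)$-equivariant $d$-morphism $1\to Z_0(S^{d-1})$ of~$\sE$ lying over the disk $D^d\colon\emptyset\to S^{d-1}$.
It is \emph{nondegenerate} if it is the unit of an adjunction between the values of~$Z_0$ on the two hemispheres.
\end{definition}

By Remark~\ref{unwind}, a vacuum assigns to each geometric disk $D$ a state in $Z_0(\partial D)$, in such a way that time evolution along an annulus carries the state of a disk to the state of the enlarged disk.

\begin{proof}[Proof of Theorem \ref{intro.vacuum}]
The functor $Y\mapsto Y^{<d}$ has a right adjoint~$\rho$, obtained by applying $\glob$ to the $d$-uple Segal space $(\bm',k)\mapsto(Y_{\bm',0})^{k+1}$.
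Both functors preserve finite products.
The object $\rho Y$ has the same cells as~$Y$ in dimensions less than~$d$, and a contractible space of $d$-morphisms between any two parallel $(d-1)$-morphisms.
Completion induces equivalences on spaces of $d$-morphisms with fixed boundary, so
$$Y\simeq\widehat Y\times_{\rho\widehat Y}\rho Y.$$
Hence extending a symmetric monoidal map $\B^{<d}\to Y$ to~$\B$ is the same as extending its composite with $Y\to\widehat Y$.
Apply this to $Y=\sE$ and $Y=\B$.
By Theorem~\ref{transfer}, strict field theories extending $Z_0$ are thus the same as sections of $\widehat\sE\to\widehat\B$ that extend the completion $\widehat Z_0$ of~$Z_0$.

Since $\widehat\B$ has duals, every section factors through $\widehat\sE^\fd$.
So there are no extensions unless $Z_0(\pt)$ is nuclear.
Suppose that it is.
Apply Theorem~\ref{topological}(2) in dimension $d-1$ to $\widehat\sE^\fd$ and to~$\widehat\sE$, with noninvertible $d$-morphisms discarded.
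It shows that a functor to~$\widehat\sE$ lifts to $\widehat\sE^\fd$, uniquely, as soon as its value on $\pt$ does.
Thus $\widehat Z_0$ factors through $\widehat\sE^\fd$.
Now apply Theorem~\ref{topological}(3) to $\widehat\sE^\fd$ and to~$\widehat\B$.
The identity functor of~$\widehat\B$ corresponds to the disk.
Taking fibers over it identifies the space of extensions with the space of nondegenerate vacua.
\end{proof}

\subsection{The underlying nonextended field theory}\label{sec.states}

Let $\Cob^\cS$ consist of the cells over~$\RR^0$ of multidegree $(1,\dots,1,\bullet)$ whose faces in the first $d-1$ directions are empty.
Its objects are germs of $\cS$-manifolds along closed cooriented hypersurfaces, and its morphisms are thick bordisms, as in Kontsevich--Segal \cite{KS}.
Let $\sV=\Omega^{d-1}\sC(\RR^0)$ consist of the cells of the same multidegrees whose faces in the first $d-1$ directions are the monoidal unit.

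\begin{proposition}\label{states}
Suppose that $\sV$ is an ordinary category, such as the category of Hilbert spaces.
Every field theory $(\B',Z)$ determines a symmetric monoidal functor $\check Z\colon\Cob^\cS\to\Ind(\sV)$ that agrees with~$Z$ on closed $d$-manifolds.
Up to isomorphism, $\check Z$ depends only on the path component of $(\B',Z)$ in $\FFT(\cS,\sC)$.
\end{proposition}

\begin{proof}
Call an object of $\Cob^\cS$ \emph{marked} if its image in $\Omega^{d-1}\B$ is equipped with a lift to $\Omega^{d-1}\B'$.
The map $\Omega^{d-1}\B'\to\Omega^{d-1}\B$ is fully faithful.
Hence $Z$ gives a symmetric monoidal functor to~$\sV$ on marked objects and all bordisms between them.
The map is also essentially surjective.
So the cylinder on any object~$Y$ is a composite of two bordisms through a hypersurface that admits a marking.

Choose a representative of the germ~$Y$.
By applying the last observation to a sequence of disjoint cylinders, choose marked cuts $Y_1<Y_2<\cdots$ in it that converge to~$Y$ from the negative side.
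Let $\check Z(Y)$ be the ind-object $Z(Y_1)\to Z(Y_2)\to\cdots$.
Any two such sequences eventually lie in a common representative and interleave.
The regions between them define a canonical isomorphism of ind-objects, and these isomorphisms compose correctly.

Given a bordism $Y\to Y'$, the region from $Y_n$ to~$Y'_k$ is a bordism between marked objects for all large $n$ and~$k$.
The values of~$Z$ on these regions define a morphism $\check Z(Y)\to\check Z(Y')$.
This respects composition, since a composite through~$Y'$ can be cut along~$Y'_k$.
The sequence $Y_n\sqcup Y'_n$ converges to $Y\sqcup Y'$, so the canonical isomorphisms make $\check Z$ symmetric monoidal.
For $Y=\emptyset$ we can use the constant sequence with the unit marking, which shows that $\check Z$ agrees with~$Z$ on closed manifolds.
Finally, a morphism of field theories carries marked sequences to marked sequences and preserves their values.
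It therefore induces an isomorphism of the functors~$\check Z$.
\end{proof}

Combining this with Theorem~\ref{intro.framed} gives the following statement.

\begin{corollary}\label{determined}
Let $\cS$ be framed and let $\sV$ be an ordinary category.
Every nuclear cube functor determines a symmetric monoidal functor $\Cob^\cS\to\Ind(\sV)$.
Two strict field theories with equivalent restrictions to cubes have isomorphic functors~$\check Z$, and in particular the same partition function on every closed $\cS$-manifold.
\end{corollary}

\section{Examples}\label{examples}

In this section we use targets without smooth structure, as explained in Section~\ref{sec.conventions}.
Thus only cells over~$\RR^0$ matter.

\subsection{$d=1$ with Riemannian metrics}

An oriented Riemannian metric on a 1-manifold is the same as a framing, so we take $\cS=\theta=\Fr$.
Let $\sC$ be the category of Hilbert spaces and bounded operators, with the Hilbert tensor product.
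The category $\Cube^\cS$ has one object and one morphism for each length $t>0$.
A cube functor is therefore a Hilbert space $V$ with bounded operators $(P_t)_{t>0}$ such that $P_sP_t=P_{s+t}$.
Nuclearity reduces to the classical condition.

\begin{proposition}
The cube functor $(V,P)$ is nuclear if and only if every $P_t$ is of trace class.
\end{proposition}

\begin{proof}
Suppose that it is nuclear.
Duality data in~$\sE$ lie over duality data for the positive point in~$\B$, that is, over the negative point and the two elbows.
Let $V'$ be the Hilbert space of the dual.
Evaluating a triangle identity on the interval of length~$t$ gives
$$P_t=(P_r\otimes e)\circ(b\otimes P_s)$$
for some $r,s>0$, some vector $b\in V\otimes V'$, and some bounded functional $e$ on $V'\otimes V$.
Here $e$ and $b$ correspond to Hilbert--Schmidt operators $V\to(V')^*$ and $(V')^*\to V$.
So $P_t$ is of trace class.

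Conversely, suppose that every $P_t$ is of trace class.
Send the two points to $V$ and~$V^*$, and a circle of length~$t$ to $\operatorname{tr}P_t$.
Send an interval of length~$t$ to~$P_t$, regarded according to its endpoints as an operator on $V$ or~$V^*$, a vector in $V\otimes V^*$, or a functional on $V^*\otimes V$.
This is a strict field theory, hence a symmetric monoidal section of $\sE\to\B$.
Its value on the dualizable object $\pt$ is dualizable.
\end{proof}

\begin{remark}\label{completions}
Let $P_t=e^{-tH}$ be of trace class, with $H\ge0$ unbounded.
In the theory just constructed, multiply the vectors by $1+H$ and the functionals by $(1+H)^{-1}$.
The result is another strict theory with the same cube functor, corresponding to another completion of the state space of the negative point.
An isomorphism between the two theories that is the identity on~$V$ would act on~$V^*$ by the transpose of $1+H$, which is unbounded.
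Thus Theorem~\ref{intro.framed} would be false for strict theories and their isomorphisms.
\end{remark}

\subsection{Volume-dependent theories in any dimension}

Fix $d\ge2$ and let $\cS$ be the sheaf of fiberwise positive densities.
We define a target as follows.
Its cells of dimension less than~$d$ are iterated spans of countable sets (Haugseng \cite{Spans}).
A $d$-morphism between parallel spans with top sets $A$ and~$A'$ is a bounded operator $\ell^2(A)\to\ell^2(A')$ whose matrix entry at $(a,a')$ vanishes unless $a$ and $a'$ have the same image in every boundary set.
Composition in direction~$d$ is composition of operators.
Composition in the other directions is the tensor product of operators, restricted to $\ell^2$ of the fiber product.
Let $\sC$ be the completion.
Then $\sV$ is the category of separable Hilbert spaces.

Fix a countable set $\Lambda$ and numbers $E_\lambda\ge0$ with $\sum_\lambda e^{-tE_\lambda}<\infty$ for all $t>0$.
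Assign to a bordism of dimension less than~$d$ the set of locally constant maps from its core to~$\Lambda$.
Assign to a $d$-dimensional bordism with core~$W$ the matrix
$$Z(W)_{a',a}=\sum_\lambda\exp\Bigl(-\int_WE_{\lambda(w)}\,{\rm dvol}(w)\Bigr),$$
where $\lambda\colon W\to\Lambda$ runs over the locally constant maps that restrict to $a$ on the source and to $a'$ on the target.
The side faces are cylinders, so the restriction of~$\lambda$ to them is determined by~$a$, and also by~$a'$.
Hence this matrix satisfies the boundary condition.
It respects all compositions, because locally constant maps glue and volume is additive.
It is bounded, being a tensor product over the components of~$W$.
Indeed, a component of volume~$t$ contributes a contraction if it meets both ends, a vector or functional of norm $(\sum_\lambda e^{-2tE_\lambda})^{1/2}$ if it meets one end, and the scalar $\sum_\lambda e^{-tE_\lambda}$ if it meets neither.

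Thus $Z$ is a strict field theory, and its cube functor is nuclear.
This cube functor sends the point to~$\Lambda$ and a $d$-cube of volume~$t$ to the diagonal operator $(e^{-tE_\lambda})_\lambda$.
After adding framings to~$\cS$, Theorem~\ref{intro.framed} shows that $Z$ is its only extension, up to contractible choice.
If $\Lambda$ is infinite, a connected closed hypersurface has the infinite-dimensional state space $\ell^2(\Lambda)$, and its time evolution is compact and not invertible.
For $\Lambda=\ZZ$ and $E_n=n^2$, this is the theory of a ${\rm U}(1)$ gauge field of form degree $d-1$ on oriented manifolds, which for $d=2$ is abelian Yang--Mills theory.

\end{document}
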